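\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\NN{{\mathbb N}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\ee{{\mathbf e}}
\def\sg{\operatorname{sg}}
\def\tr{\operatorname{tr}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title[SIC fiducial vectors in dimension $n^2+3$]{A closed formula for SIC fiducial vectors in dimension $n^2+3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11R42, 33D05, 42C15, 81P15}
\keywords{Equiangular lines, Stark units, double sine function, quantum dilogarithm, five-term relation}

\begin{document}

\begin{abstract}
Let $d=n^2+3$ and $K=\QQ(\sqrt{d+1})$. A conjecture of Appleby, Bengtsson, Grassl, Harrison and McConnell describes $d^2$ equiangular lines in $\CC^d$ as the Weyl--Heisenberg orbit of a vector having one coordinate $\sqrt{-2-\sqrt{d+1}}$, the others being square roots of Stark units over $K$. We construct such a vector for every $n\ge1$. For odd $d$ its coordinates, signs included, can be taken to be Galois conjugates of explicit products of three double sines. For prime $d$ we also obtain the predicted field of definition and Galois action. The proof rests on a finite five-term relation attached to a unit of norm $-1$. The algebraic identities are proved directly; the passage to Hermitian lines uses the recent theorem of Radchenko and Wheeler on Stark's conjecture for real quadratic fields.
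\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\ee(t)=e^{2\pi it}$, let $(b_j)_{j\bmod d}$ be the standard basis of $\CC^d$, and put $Xb_j=b_{j+1}$, $Zb_j=\ee(j/d)\,b_j$. A non-zero vector $\psi$ is called \emph{fiducial} if
\begin{equation}\label{eq:sic}
|\langle\psi,X^kZ^l\psi\rangle|^2=\frac{\|\psi\|^4}{d+1}\qquad\text{for all }(k,l)\not\equiv(0,0)\bmod d .
\end{equation}
Its orbit is then a system of $d^2$ equiangular lines, or SIC. Zauner \cite{Za} conjectured that such vectors exist in all dimensions.

The coordinates of a fiducial vector are usually very complicated algebraic numbers. In dimensions $7$ and $19$, however, Appleby \cite{Ap} found solutions that are \emph{almost flat}: all coordinates but one have the same modulus. Appleby, Bengtsson, Grassl, Harrison and McConnell \cite{ABGHM} conjectured that, for every prime $d=n^2+3$, there is a fiducial vector
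\begin{equation}\label{eq:conj}
\psi=\Bigl(\sqrt{-2-\sqrt{d+1}}\,,\ \sqrt{\epsilon_1}\,,\ \dots,\ \sqrt{\epsilon_{d-1}}\Bigr).
\end{equation}
Here the $\epsilon_j$ are Stark units \cite{St} of $K=\QQ(\sqrt{d+1})$ for a modulus of norm $d$, sent to the unit circle by a Galois automorphism. The signs of the square roots are to be chosen so that the products $\psi_0\psi_j$ lie in the field of these units and are permuted in the same way by its Galois group. The conjecture is verified in \cite{ABGHM} in thirteen dimensions, the largest being $19603$. Bengtsson, Grassl and McConnell \cite{BGM} propose the same pattern for all $d=n^2+3$, with a modified basis when $d$ is even, and verify it in a number of dimensions $4p$. As far as we know, it has been established in finitely many dimensions only.

We prove that vectors of this shape exist for all $n$; see Theorems \ref{thm:main}, \ref{thm:sic} and \ref{thm:odd}. The statement on the Galois action for prime $d$ is Theorem \ref{thm:prime}. The most explicit form of the result, Theorem \ref{thm:sines}, reads as follows. Let $n$ be even and $\varepsilon=(n+\sqrt{d+1})/2$. The double sine function of periods $1,\varepsilon$ is given for $0<t<1+\varepsilon$ by
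$$
S(t)=\exp\int_0^\infty\Bigl(\frac{\sinh\bigl((2t-1-\varepsilon)s\bigr)}{2\sinh s\,\sinh\varepsilon s}-\frac{2t-1-\varepsilon}{2\varepsilon s}\Bigr)\frac{ds}s\,.
$$
Let $g$ be the cube root of unity modulo $d$ defined by $2g\equiv-(n+1)$. For $j\not\equiv0$ and $i\in\ZZ/3\ZZ$, let $k_i\in(0,d)$ be the residue of $g^ij$, and set
\begin{equation}\label{eq:sines}
v_0=\sqrt{\sqrt{d+1}-2}\,,\qquad
v_j=(-1)^{k_0k_1+k_1k_2+k_2k_0}\prod_{i=0}^2S\Bigl(1+\frac{k_i\varepsilon-k_{i-1}}d\Bigr).
\end{equation}
\emph{These numbers are algebraic, and every automorphism of $\overline\QQ$ that changes the sign of $\sqrt{d+1}$ turns $(v_0,\dots,v_{d-1})$ into a fiducial vector.}

\subsection{Earlier work on Stark units and five-term relations}

Write $(x;q)_\infty=\prod_{k\ge0}(1-xq^k)$. Stark units of real quadratic fields are values, at real points, of the quotient of this product by one of its modular transforms; see Shintani \cite{Sh} and Kopp \cite{Ko}. Appleby, Flammia and Kopp \cite{AFK} built from $d^2-1$ such values a candidate for the \emph{projector} onto a fiducial vector. They reduced Zauner's conjecture to Stark's conjectures and to a convolution identity. That identity has since been proved \cite{RW,AFK2}, as a consequence of the finite five-term relation discovered by Radchenko and Wheeler \cite{RW}. The last two authors then obtained the rank one Stark conjecture for real quadratic fields \cite{RW2}.

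These works give the scalar products in \eqref{eq:sic}, and we make no new claim about the mere existence of SICs. They leave each \emph{coordinate} of $\psi$ as a sum of $d$ terms from a large class field. The content of \eqref{eq:conj} is that this sum reduces to a single term from a much smaller field.

The relation of \cite{RW} is attached to a unit of norm $1$. We establish a companion relation for a unit of norm $-1$, Proposition \ref{prop:minus}, which writes each of the $d$ terms as a Fourier sum of products of square roots of Stark units. A symmetry of order three then makes the double sum collapse. The contour argument that leads from an integral to a finite sum is taken from \cite{RW} and has a forerunner in \cite{GK}. We carry it out for both signs of the norm at once, so that all roots of unity are fixed in one normalization.

\subsection{Plan of the paper}
In Section \ref{sec:main} we define two functions $F$ and $\Psi$, state the main formula and deduce the existence of almost flat fiducial vectors. Section \ref{sec:odd} treats odd dimensions, formula \eqref{eq:sines} and prime dimensions. The main formula is proved in Section \ref{sec:proof}, which does not use \S\ref{subsec:galois} or Section \ref{sec:odd}.

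\subsection{The role of Stark's conjecture}
Theorems \ref{thm:main} and \ref{thm:sines} and the identities \eqref{eq:odd} need only classical properties of the double sine function. Arithmetic enters through Theorem \ref{thm:RW}, which we quote and do not reprove. Every statement that a Galois conjugate vector is fiducial depends on it. The identification with Stark units in \S\ref{subsec:prime} uses Shintani's formula.

\section{Closed formula for the fiducial vector}\label{sec:main}

Fix $n\ge1$ and put
$$
d=n^2+3,\quad \xi=\sqrt{d+1},\quad\varepsilon=\frac{n+\xi}2,\quad\eta=\varepsilon^2,\quad u=\varepsilon^3 .
$$
Let $x'$ denote the conjugate of $x\in K=\QQ(\xi)\subset\RR$. Then $\varepsilon'=-1/\varepsilon$, $\xi=\varepsilon+1/\varepsilon$, and
\begin{equation}\label{eq:units}
\begin{gathered}
\eta-1=n\varepsilon,\qquad 1+\eta+\eta^2=d\eta,\qquad u^2-1=ndu,\\
u\mp1=\varepsilon(\varepsilon\mp1)(\xi\pm1),\qquad d\varepsilon-u=\xi .
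\end{gathered}
\end{equation}
Fix a lattice $L=\ZZ+\ZZ\tau\subset K$ with $\tau>\tau'$ and $\varepsilon L=L$. One may take $\tau=\varepsilon$, and every ideal class of $K$ also contains such a lattice. Let $\omega(x,y)=(x'y-xy')/(\tau-\tau')$, so that $\omega(1,\tau)=1$ and
\begin{equation}\label{eq:omega}
\omega(\mu x,y)=\omega(x,\mu'y),\qquad \omega(x,y)z+\omega(y,z)x+\omega(z,x)y=0 .
\end{equation}
For $0\ne\mu\in\ZZ[\varepsilon]$, the group $T[\mu]=\mu^{-1}L/L$ has order $|\mu\mu'|$. Congruences in $K$ are modulo $L$.

\subsection{Quotients of infinite products}

For $\Im(\beta/\alpha)>0$ let
$$
\varphi_{\alpha,\beta}(t)=\frac{\bigl(\ee(t/\alpha);\ee(\beta/\alpha)\bigr)_\infty}{\bigl(\ee((t-\alpha)/\beta);\ee(-\alpha/\beta)\bigr)_\infty}\,.
$$
This quotient extends meromorphically, in $t/\alpha$ and $\beta/\alpha$, to $\beta/\alpha\notin(-\infty,0]$; see \cite{Sh,Fa}, or the explicit formula in \cite{Zh}. Suppose that $\alpha,\beta>0$ have an irrational ratio. Then its zeros are the points $-k\alpha-l\beta$ with $k,l\ge0$, its poles are the points $k\alpha+l\beta$ with $k,l\ge1$, and all of them are simple. It tends to $1$ as $\Im t\to+\infty$, uniformly in vertical strips. These facts are collected in \cite[Appendix A]{AK}.

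From now on $\alpha$ and $\beta$ are positive primitive elements of $L$. Choose $\alpha^*\in L$ with $\omega(\alpha,\alpha^*)=1$, and put $E_\alpha(z)=\bigl(\ee(z/\alpha);\ee(\alpha^*/\alpha)\bigr)_\infty$. This product converges when $\tau$ is moved into the upper half-plane, the elements of $L$ moving with it. There it satisfies
\begin{equation}\label{eq:rec}
E_\alpha(z+\alpha)=E_\alpha(z),\qquad E_\alpha(z)=\bigl(1-\ee(z/\alpha)\bigr)E_\alpha(z+\alpha^*).
\end{equation}
If $\omega(\alpha,\beta)>0$, regrouping the factors gives
\begin{equation}\label{eq:prod}
\frac{E_\alpha(z)}{E_\beta(z+\beta^*)}=\prod_\lambda\varphi_{\alpha,\beta}(z+\lambda),
\end{equation}
where $\lambda$ runs over the elements $k\alpha+l\beta$ of $L$ with $k,l\in\QQ\cap[0,1)$.

Hence all the quotients $E_\alpha(z)/E_\beta(z+\lambda)$, $\lambda\in L$, have a meaning at our real $\tau$. They are meromorphic in $z$, have no zero or pole outside $L$, and tend to $1$ as $\Im z\to+\infty$. They multiply as the notation suggests and obey \eqref{eq:rec}. The symbol $E_\alpha$ will be used only inside such quotients. By \eqref{eq:prod}, the function $R_{\alpha,\beta}(z)=E_\alpha(z)/E_\beta(z)$ has a finite non-zero value $r_{\alpha,\beta}$ at $z=0$.

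\begin{lemma}\label{lem:sym}
Every quotient is unchanged by each of the substitutions
$$
{\rm(a)}\ \ E_\alpha(z)\mapsto\overline{E_{\varepsilon\alpha}(-\varepsilon\bar z)}\,,\qquad
{\rm(b)}\ \ E_\alpha(z)\mapsto1\big/\,\overline{E_\alpha(\alpha^*-\bar z)}\,.
$$
Moreover $|r_{\alpha,\beta}|^2=\beta/\alpha$.
\end{lemma}

\begin{proof}
We may take $(\varepsilon\alpha)^*=-\varepsilon\alpha^*$, so both new symbols obey \eqref{eq:rec}. The new quotient divided by the old one is therefore independent of $\lambda$ and $L$-periodic in $z$. It is constant since $L$ is dense in $\RR$, and it tends to $1$ at $+i\infty$. For real $t$, (b) gives
$$
\overline{R_{\alpha,\beta}(t)}\,R_{\alpha,\beta}(-t)=\frac{1-\ee(-t/\alpha)}{1-\ee(-t/\beta)}\,,
$$
and we let $t\to0$.
\end{proof}

By composing these substitutions, one may also replace $E_\alpha(z)$ by
$$
{\rm(c)}\ \ E_{\eta\alpha}(\eta z),\qquad
{\rm(d)}\ \ \overline{E_{u\alpha}(-u\bar z)},\qquad
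{\rm(e)}\ \ 1/E_{u\alpha}\bigl(u(z-\alpha^*)\bigr).
$$

Let $\sg(\lambda)$ be $1$ for $\lambda\in2L$ and $-1$ for the other $\lambda\in L$. It satisfies $\sg(\lambda+\mu)=\sg(\lambda)\sg(\mu)(-1)^{\omega(\lambda,\mu)}$. For $x\in K$ put
$$
J(\lambda,x)=\sg(\lambda)\,\ee\bigl(\tfrac12\omega(\lambda,x)\bigr),\qquad
\theta_\alpha(x)=\ee\Bigl(\frac{x\,(\omega(\alpha,x)-1)}{2\alpha}\Bigr).
$$
Then $J(\lambda+\mu,x)=J(\lambda,x+\mu)J(\mu,x)$. From $x=\omega(\alpha,x)\alpha^*+\omega(x,\alpha^*)\alpha$ we get
\begin{equation}\label{eq:theta}
\frac{\theta_\alpha(x+\alpha)}{\theta_\alpha(x)}=J(\alpha,x),\qquad
\frac{\theta_\alpha(x+\alpha^*)}{\theta_\alpha(x)}=-\ee(x/\alpha)\,J(\alpha^*,x).
\end{equation}

\begin{lemma}\label{lem:phase}
Let $x\in K\setminus L$, $\lambda\in L$ and $Y=E_\alpha(x)/E_\beta(x+\lambda)$. Then
$$
\frac Y{\overline Y}\cdot\frac{\theta_\alpha(x)\,J(\lambda,x)}{\theta_\beta(x+\lambda)}=\frac{r_{\alpha,\beta}}{\overline{r_{\alpha,\beta}}}\,.
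$$
\end{lemma}

\begin{proof}
By \eqref{eq:rec} and \eqref{eq:theta}, the left side is independent of $\lambda$ and $L$-periodic in $x$. Take $\lambda=0$. By \eqref{eq:omega},
$$
\frac{\theta_\alpha(x)}{\theta_\beta(x)}=\ee\Bigl(\frac{\omega(\alpha,\beta)x^2+(\alpha-\beta)x}{2\alpha\beta}\Bigr).
$$
It remains to let $x$ tend to $0$ in $\RR$ within its class modulo $L$.
\end{proof}

\subsection{The functions $F$ and $\Psi$}

For $x\in K\setminus L$, define
\begin{align}
F(x)&=\frac{E_1(x)}{E_{u^2}(u^2x)}&&\text{if }(u^2-1)x\in L,\label{eq:F}\\
\Psi(x)&=\frac{\sqrt u}{r_{1,u}}\,\theta_1(x)\,\frac{E_1(x)}{E_u(-ux)}&&\text{if }(u+1)x\in L.\label{eq:Psi}
\end{align}

\begin{proposition}\label{prop:FPsi}
{\rm(i)} For $\lambda\in L$,
$$
F(x+\lambda)=F(\eta x)=F(x),\qquad\Psi(x+\lambda)=J(\lambda,x)\Psi(x),\qquad\Psi(\eta x)=\Psi(x).
$$

{\rm(ii)} One has $r_{1,u^2}=u$, and $F(x)=1$ if $(u-1)x\in L$.

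{\rm(iii)} If $(u+1)x\in L$, then
$$
|\Psi(x)|^2=F(x),\qquad\Psi(x)^2=J\bigl((u+1)x,x\bigr)F(x),\qquad\overline{\Psi(x)}\,\Psi(-x)=-1 .
$$
\end{proposition}

\begin{proof}
(i) The behaviour under $L$ follows from \eqref{eq:rec} and \eqref{eq:theta}. Let $F_\alpha$ and $\Psi_\alpha$ be obtained by multiplying all subscripts in \eqref{eq:F} and \eqref{eq:Psi} by $\alpha$. Applying (c) three times shows that $F_\alpha$ is independent of $\alpha$. By (d), we have $R_{u\alpha,u\beta}(-ux)=\overline{R_{\alpha,\beta}(x)}$ and $r_{\alpha,u\alpha}/r_{\beta,u\beta}=r_{\alpha,\beta}/\overline{r_{\alpha,\beta}}$. So $\Psi_\alpha=\Psi_\beta$ by Lemma \ref{lem:phase}. Finally, (c) gives $F_\eta(\eta x)=F_1(x)$ and $\Psi_\eta(\eta x)=\Psi_1(x)$.

(ii) By (d), $r_{1,u^2}=r_{1,u}\,r_{u,u^2}=|r_{1,u}|^2=u$. Next, let $(u^2-1)x\in L$ and $y\equiv(u-1)x$. Substitution (e) gives
\begin{equation}\label{eq:swap}
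\frac{E_1(x+y)}{E_u(u(x-\tau))}=\frac{E_{u^2}(u^2x)}{E_u(u(x+y-\tau))}=\frac1{F(x)}\cdot\frac{E_1(x)}{E_u(u(x+y-\tau))}\,.
\end{equation}
If $(u-1)x\in L$, take $y=0$.

(iii) Let $Y(x)=E_1(x)/E_u(-ux)$. By (d), $\overline{Y(x)}=E_u(-ux)/E_{u^2}(u^2x)$, whence $F=|Y|^2=|\Psi|^2$. Since $\theta_u(-ux)=1/\theta_1(x)$, Lemma \ref{lem:phase} with $\lambda=-(u+1)x$ gives $\Psi/\overline\Psi=J((u+1)x,x)$. By (b), $\overline{Y(x)}\,Y(\tau-x)=1$. Therefore
$$
\overline{\Psi(x)}\,\Psi(\tau-x)=\frac{\theta_1(\tau-x)}{\theta_1(x)}=\ee\bigl(\tfrac12\omega(x,\tau)\bigr)=-J(\tau,-x),
$$
and (i) gives the last relation.
\end{proof}

\subsection{The main formula}

Put
$$
H=T[d]\cong(\ZZ/d\ZZ)^2,\qquad P=T[\xi+1],\qquad Q=T[\xi-1].
$$
Then $P$ and $Q$ are subgroups of order $d$ of $H$. Consider the bicharacter $\kappa(x,y)=\ee\bigl(d\,\omega(\eta x,y)\bigr)$ of $H$. Since $\eta+\eta^{-1}=d-1$,
\begin{equation}\label{eq:comm}
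\kappa(x,y)/\kappa(y,x)=\ee\bigl(-d\,\omega(x,y)\bigr),
\end{equation}
which is a non-degenerate pairing. As $\xi\pm1$ has norm $-d$, the form $d\,\omega$ is integral on $(\xi\pm1)^{-1}L$. So $\kappa$ is trivial on $P\times P$ and on $Q\times Q$, and each of $P$, $Q$ is its own orthogonal for \eqref{eq:comm}.

Let $W\ni0$ be a system of representatives of $H/P$, and let $(b_w)_{w\in W}$ be the standard basis of $\CC^W$. Inducing the trivial character of $P$, we obtain matrices $D_x$, $x\in H$, with
$$
D_xD_y=\kappa(x,y)D_{x+y},\qquad D_ab_0=b_0\ \ (a\in P),\qquad D_wb_0=b_w\ \ (w\in W).
$$
They are monomial, their non-zero entries are roots of unity, and $\tr D_x=0$ for $x\ne0$. By \eqref{eq:comm} and the Stone--von Neumann theorem, they coincide with the $X^kZ^l$ up to scalars and a unitary change of basis.

By \eqref{eq:units}, $(1-u)w\equiv(\xi+1)w$ on $H$, and this map induces a bijection $H/P\to Q$. Define
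\begin{equation}\label{eq:v}
v(0)=\sqrt{\xi-2}\,,\qquad v(w)=\Psi\bigl((1-u)w\bigr)\,\ee\bigl(\tfrac d2\,\omega(w,\varepsilon w)\bigr)\quad(w\in H\setminus P).
\end{equation}
Here $w$ is lifted to $K$ in any way; formula \eqref{eq:column} will show that the lift is immaterial. Put $v^*(0)=-v(0)$, and $v^*(w)=1/v(w)$ for $w\notin P$.

\begin{theorem}\label{thm:main}
The matrix
$$
\Pi=\frac1d\Bigl(I-\frac1\xi\sum_{x\in H\setminus\{0\}}F(x)D_x\Bigr)
$$
is an idempotent of rank one, and $\tr(\Pi D_x^{\mp1})=-F(x)^{\pm1}/\xi$ for $x\ne0$. Its entries are
\begin{equation}\label{eq:main}
\Pi_{w_1,w_2}=\frac{v(w_1)\,v^*(w_2)}{\xi(\xi-1)}\qquad(w_1,w_2\in W).
\end{equation}
\end{theorem}

The first sentence is a form of the convolution identity of \cite{AFK,RW,AFK2}. The new assertion is \eqref{eq:main}. Both are proved in Section \ref{sec:proof}.

\subsection{Passage to the unit circle}\label{subsec:galois}

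Let $\sigma$ be any automorphism of $\overline\QQ\subset\CC$ with $\sigma\xi=-\xi$.

\begin{theorem}[Radchenko--Wheeler]\label{thm:RW}
The numbers $F(x)$ are algebraic, and $|\sigma F(x)|=1$.
\end{theorem}

Algebraicity is \cite[Theorem 1]{RW}. The second assertion comes from \cite{RW2}, and we use it in the form recorded in \cite[\S1.2]{GRW}. To compare notations, let $\gamma\in{\rm SL}_2(\ZZ)$ be the matrix of $u^2$ in the basis $(\tau,1)$. The number $F_\gamma(m_1,m_2)$ of those papers is a root of unity times $F\bigl((m_1\tau+m_2)/(1-u^2)\bigr)$. We need $|\sigma F(x)|=1$ only for $x\in Q$.

\begin{theorem}\label{thm:sic}
For every $n\ge1$, the vector $\psi=\sum_{w\in W}\sigma\bigl(v(w)\bigr)\,b_w$ is fiducial for the Weyl--Heisenberg group generated by the $\sigma D_x$. One has $\psi_0^2=-2-\sqrt{d+1}$. For $w\ne0$, $\psi_w$ has modulus $1$, and $\psi_w^2$ is a root of unity times $\sigma F\bigl((\xi+1)w\bigr)$.
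\end{theorem}

\begin{proof}
Proposition \ref{prop:FPsi}(iii) and Theorem \ref{thm:RW} show that the $v(w)$ are algebraic and give the assertions on the $\psi_w$. Since $\psi_0$ is purely imaginary, $\sigma v^*(w)=\overline{\psi_w}$ for all $w\in W$. Also
$$
\sigma\bigl(\xi(\xi-1)\bigr)=\xi^2+\xi=(\xi+2)+(d-1)=\|\psi\|^2 .
$$
By \eqref{eq:main}, $\sigma\Pi$ is therefore the orthogonal projector onto $\CC\psi$. The matrices $\sigma D_x$ are unitary and still have a non-degenerate commutator pairing. For $x\ne0$,
$$
\frac{|\langle\psi,(\sigma D_x)\psi\rangle|^2}{\|\psi\|^4}=\sigma\bigl(\tr(\Pi D_x)\tr(\Pi D_x^{-1})\bigr)=\frac1{d+1}\,.\qedhere
$$
\end{proof}

When $n$ is odd, $P$ contains $T[2]$ and is not cyclic. This accounts for the modified basis of \cite{BGM}. For $n=1$ one has $P=Q$, so $F=1$ on $Q\setminus\{0\}$, and $\psi$ is $\bigl(\sqrt{2+\sqrt5},1,1,1\bigr)$ up to roots of unity.

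\section{Odd dimensions, double sines and Stark units}\label{sec:odd}

In this section $n$ is even, so that $d$ is odd.

\subsection{The standard basis}

The group $P\cap Q$ is killed by $2$, so $H=P\oplus Q$. By \eqref{eq:comm}, $P$ is dual to $Q$. Hence $Q\oplus Q\cong(\ZZ/d\ZZ)^2$, and $Q$ is cyclic. Fix a generator $x_1$, define $w_j\in Q$ by $2w_j=jx_1$, and take $W=Q$, $b_j=b_{w_j}$, $v_j=v(w_j)$. Then $D_{w_j}=X^j$, and the $D_a$, $a\in P$, are the powers of $Z$.

\begin{theorem}\label{thm:odd}
The $v_j$ are real and, for $j\not\equiv0$,
\begin{equation}\label{eq:odd}
v_j^2=F(jx_1),\qquad v_jv_{-j}=-1,\qquad\sum_{k\bmod d}v_kv_{2j-k}=(\xi-1)\,v_j^2 .
\end{equation}
The vector $\psi=(\sigma v_j)_j$ satisfies \eqref{eq:sic}, and $\langle\psi,X^{-2j}\psi\rangle=\|\psi\|^2\,\psi_j^2/\sqrt{d+1}$ for $j\not\equiv0$.
\end{theorem}

\begin{proof}
Let $w$ lift $w_j$ and let $x=(1-u)w\equiv jx_1$. Then $(u+1)x=-ndu\,w$ lies in $2L$, and $\omega(ux,x)=-nd\,\omega(uw,w)$ is an even integer. The number $d\,\omega(w,\varepsilon w)$ is an integer too. Proposition \ref{prop:FPsi}(iii) now gives $v_j^2=F(x)>0$ and $\overline{v_j}\,v_{-j}=-1$.

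It follows that $v^*(w_k)=-v_{-k}$ for all $k$. Since $X^{2j}=D_{jx_1}$, Theorem \ref{thm:main} gives
$$
-\frac{v_j^2}\xi=\tr(\Pi X^{-2j})=-\frac1{\xi(\xi-1)}\sum_kv_{-k}v_{k+2j}\,.
$$
This proves \eqref{eq:odd}. The automorphism $\sigma$ fixes $X$ and permutes the powers of $Z$, so Theorem \ref{thm:sic} gives \eqref{eq:sic}. The last assertion is the image under $\sigma$ of the first equality above.
\end{proof}

The link between coordinates and scalar products in Theorem \ref{thm:odd} was observed in \cite{ABGHM}. The next statement was suggested by Scott's computations \cite{Sc}; see also \cite{VO}.

\begin{corollary}
For every $m\ge1$ there is a real fiducial vector in dimension $4m^2+3$.
\end{corollary}

\begin{proof}
We have $\overline{\psi_k}=-\psi_{-k}$ for all $k$, so the discrete Fourier transform of $i\psi$ is real. This transform permutes the $X^kZ^l$ up to scalars.
\end{proof}

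\subsection{A product of three double sines}

\begin{theorem}\label{thm:sines}
Let $\tau=\varepsilon$ and $2g\equiv-(n+1)\bmod d$. Then $x_1=(\varepsilon-g^2)/d$ generates $Q$, and the corresponding $v_j$ are given by \eqref{eq:sines}.
\end{theorem}

\begin{proof}
We have $g^2+g+1\equiv0$ and $g^{-1}-g\equiv n$ modulo $d$. Put $h_i=k_i/d$ and $y_i=h_i\varepsilon-h_{i-1}$. These congruences give $y_0+y_1+y_2\in L$ and $-\varepsilon y_i\in y_{i+1}+\ZZ\varepsilon$. Hence $(1-\varepsilon+\varepsilon^2)y_0\in L$, that is, $y_0\in Q$. Moreover $y_0\equiv jx_1$, and $x_1$ has order $d$.

Write $R=R_{1,\varepsilon}$. By Lemma \ref{lem:sym}(a),
$$
\frac{E_1(y_0)}{E_u(-uy_0)}=\frac{E_1(y_0)}{E_\varepsilon(-\varepsilon y_2)}\cdot\frac{E_\varepsilon(-\varepsilon y_2)}{E_\eta(\eta y_1)}\cdot\frac{E_\eta(\eta y_1)}{E_u(-uy_0)}=R(y_0)\,\overline{R(y_2)}\,R(y_1),
$$
and likewise $r_{1,u}=R(0)\overline{R(0)}R(0)$. The meromorphic function $S$ satisfies
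$$
S(t)=2\sin(\pi t)\,S(t+\varepsilon)=2\sin(\pi t/\varepsilon)\,S(t+1),\qquad S(1)=\sqrt\varepsilon .
$$
Comparison with \eqref{eq:rec} gives
$$
\frac{R(t)}{R(0)}=\frac{S(1+t)}{\sqrt\varepsilon}\,\ee\bigl(-\tfrac14\ell(t)\bigr),\qquad\ell(t)=\frac{t(t+1-\varepsilon)}\varepsilon\,.
$$
With $p_i=h_i(h_i-1)$, we have
$$
\ell(y_i)=(p_i+p_{i-1})\varepsilon-np_{i-1}-2h_ih_{i-1}+h_i+h_{i-1}.
$$
In \eqref{eq:Psi} the multiples of $\varepsilon$ in the exponents cancel, and we find
$$
\Psi(y_0)=\ee(\Omega/2)\prod_iS(1+y_i),\qquad
\Omega=\tfrac n2(p_0+p_2-p_1)+h_0h_1-h_1h_2-h_0+h_2 .
$$

Lift $w_j$ to $w\in\frac2dL$, and put $x=(1-u)w$, $\lambda=x-y_0\in L$. Then
$$
v_j=\sg(\lambda)\,\ee(N/2)\prod_iS(1+y_i),\qquad N=\Omega+\omega(x,y_0)+d\,\omega(w,\varepsilon w).
$$
The product is positive and $v_j$ is real, so $N$ is an integer. All the rational numbers involved have odd denominators, and we may reduce them modulo $2$. Then $h_i\equiv k_i$, $p_i\equiv0$, and the last two terms of $N$ vanish. So $N\equiv k_0k_1+k_1k_2+k_0+k_2$. Finally $d\lambda\in k_0\varepsilon+k_2+2L$, whence $\sg(\lambda)=(-1)^{k_0+k_2+k_0k_2}$.
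\end{proof}

For $d=7$, formula \eqref{eq:sines} gives $v_0\approx0.910$, $v_1=v_2=v_4\approx1.372$ and $v_3=v_5=v_6\approx-0.729$. For $d=19$ it gives $v_1\approx-1.325$, $v_2\approx2.006$ and $v_4\approx2.756$. At $j=1$, both sides of the last identity \eqref{eq:odd} are about $3.44$ in the first case and about $6.10$ in the second.

\subsection{Stark units and prime dimensions}\label{subsec:prime}

Let $d$ be prime, let $\mathfrak p=(\xi-1)\mathcal O_K$, and let $L$ be a fractional ideal of $\mathcal O_K$ with $0<\tau'<1<\tau$. Denote by $\infty_2$ the place $x\mapsto x'$. For a ray class $\mathfrak c$ modulo $\mathfrak p\infty_2$, the Stark unit is
$$
\epsilon_{\mathfrak c}=\exp\bigl(\zeta'(0,\mathfrak c)-\zeta'(0,\mathfrak{rc})\bigr),
$$
where $\mathfrak r$ is the class of the $(t)$ with $t\equiv1\bmod\mathfrak p$ and $t'<0$.

The group of units congruent to $1$ modulo $\mathfrak p$ is generated by $-u$. Indeed, it contains $-u$ and not $-1$, so it is cyclic and $-u$ is an odd power of a generator. If $-u$ were not itself a generator, there would be one of the form $-u_0$, with $1<u_0\le\varepsilon$ and $u_0u_0'=-1$. Then $u_0+1\in\mathfrak p$ would have norm $u_0-1/u_0\in(0,n]$, which is impossible as $n<d$.

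Thus $u^2$ generates the totally positive units of this group, and $-u$ has signs $(-,+)$. In this situation Shintani's formula, as stated in \cite[\S2.3]{RW}, reads $|F(x)|=\epsilon_{\mathfrak c}^{-1}=\epsilon_{\mathfrak{rc}}$. Here $x$ is a totally positive lift of an element of $Q\setminus\{0\}$ and $\mathfrak c$ is the class of $x\mathfrak pL^{-1}$. By \eqref{eq:odd}, there is therefore a ray class $\mathfrak c_1$ such that
\begin{equation}\label{eq:stark}
v_j^2=\epsilon_{(j)\mathfrak c_1}\qquad(1\le j\le d-1).
\end{equation}
So the fiducial vector of Theorem \ref{thm:odd} has the form \eqref{eq:conj}. It remains to check the rule for the signs.

\begin{theorem}\label{thm:prime}
Let $d$ be prime and $t_j=v_0v_j$. Suppose that $\gamma\in{\rm Gal}(\overline\QQ/K)$ and $m\in(\ZZ/d\ZZ)^\times$ satisfy $\gamma(v_j^2)=v_{mj}^2$ for all $j$. Then $\gamma t_j=t_{mj}$ for all $j$. In particular, every $t_j$ lies in the field generated over $K$ by the Stark units \eqref{eq:stark}.
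\end{theorem}

\begin{proof}
Let $*$ denote convolution on $\ZZ/d\ZZ$. By \eqref{eq:odd}, $(t*t)_{2j}=(\xi-1)t_j^2$ for $j\not\equiv0$, while $t_0$ and $(t*t)_0$ lie in $K$. So the vectors $y=(\gamma t_j)$ and $z=(t_{mj})$ satisfy $y_j^2=z_j^2$ and $y*y=z*z$. Hence $y+z$ and $y-z$ have disjoint supports, and so do their Fourier transforms. For a non-zero function on a group of prime order $d$, the sizes of its support and of that of its transform add up to at least $d+1$ \cite{Ta}. Thus one of $y\pm z$ is zero. As $y_0=z_0\ne0$, we get $y=z$. The case $m=1$ gives the last assertion.
\end{proof}

The reciprocity law of Stark's conjecture says that the Artin symbol of $(m)$ satisfies the hypothesis of Theorem \ref{thm:prime}. So the $t_j$ are permuted in the same way as the Stark units, which is the prescription of \cite{ABGHM}. We have proved this Galois statement for prime $d$ only.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

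Let $\beta$ be $u$ or $u^2$. Put $s=\beta\beta'=\pm1$ and $c=\omega(1,\beta)>0$, and take $\beta^*=s\beta\tau$. We first evaluate an integral, then convert it into a finite sum, and finally specialize $\beta$. We write $\NN=\{0,1,2,\dots\}$.

\subsection{Preliminary formulas}

Consider the group
$$
M=\bigl\{z=(z_1,z_2)\in\CC/\ZZ\times\CC/\beta\ZZ:\ z_1-z_2\in L\bigr\},
$$
and identify $t\in\CC$ with $(t,t)$. Then $M$ is the union of $c$ cosets of $\CC$, which we regard as the components of a Riemann surface. Let
$$
A=(\tau,0),\quad B=(0,-\beta^*),\quad\Lambda=\ZZ A\oplus\ZZ B,\quad\Lambda^+=\NN A+\NN B .
$$
We have $M=\CC+\Lambda$ and $\CC\cap\Lambda=L$, with $\lambda=\omega(1,\lambda)A-\omega(\beta,\lambda)B$ for $\lambda\in L$. In particular, \emph{a $\Lambda$-periodic meromorphic function on $M$ is constant}.

By \eqref{eq:omega}, there is a homomorphism $\rho:M\to\CC$ with $\rho(t)=t$, $\rho(A)=\beta/c$ and $\rho(B)=1/c$. It is a coordinate on each component, and vertical strips will refer to it. There is a symmetric bicharacter $\chi$ of $M$ with
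$$
\chi(t,z)=\ee\bigl(ct\rho(z)/\beta\bigr),\qquad\chi(A,z)=U:=\ee(z_1),\qquad\chi(B,z)=V:=\ee(z_2/\beta).
$$
Indeed, these rules define a symmetric bicharacter of $\CC\oplus\Lambda$ which depends only on the image of its second argument in $M$. If $w\in M$ has coordinates in $K$, then
\begin{equation}\label{eq:chi}
\chi(z,w)=\ee\Bigl(z_1\,\omega(1,w_1)-\frac{z_2}\beta\,\omega(\beta,w_2)+\omega(w_1,z_1-z_2)\Bigr),
\end{equation}
because both sides are holomorphic characters of $z\in M$ and agree at $A$ and $B$.

The function $\Phi(z)=E_1(z_1)/E_\beta(z_2+\beta^*)$ is meromorphic on $M$ and satisfies
\begin{equation}\label{eq:Phi}
\Phi(z)=(1-U)\,\Phi(z+A)=(1-V)\,\Phi(z+B).
\end{equation}
By \eqref{eq:prod} it has a simple zero at $0$. By \eqref{eq:Phi}, its zeros are then the points of $-\Lambda^+$ and its poles those of $A+B+\Lambda^+$, all simple. Moreover
\begin{equation}\label{eq:PhiAB}
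\Phi(B)=r_{1,\beta},\qquad\Phi(A)=r_{1,\beta}/\beta .
\end{equation}
The function $\Theta(z)=\Phi(z)\Phi(A+B-z)$ has no zero or pole. Translation by $A$ or $B$ multiplies it by $-1/U$ or $-1/V$. Hence, for each $y\in M$,
\begin{equation}\label{eq:Theta}
\Theta(z+y)\,\chi(z,y)/\Theta(z)\quad\text{is independent of }z .
\end{equation}
It follows that, in vertical strips, $\Phi(z+x)/\Phi(z+y)$ tends to $1$ as $\Im\rho(z)\to+\infty$, and is $O(|\chi(z,y-x)|)$ as $\Im\rho(z)\to-\infty$. Note also that $|\chi(z,w)|=|\ee(c\rho(z)\rho(w)/\beta)|$.

\subsection{A five-term integral}

A \emph{contour} will consist of one path from $-i\infty$ to $+i\infty$ in each component of $M$, vertical outside a compact set. Put
$$
f_{y,w}(z)=\frac{\Phi(z+A+B)}{\Phi(z+y)}\,\chi(z,w).
$$
The next formula is known; see \cite{FKV} for $c=1$, and \cite{Di} or \cite[\S2.2]{RW} in general. We include a proof in our normalization.

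\begin{lemma}\label{lem:int}
Let $y\notin-\Lambda^+$, $\Re\rho(w)>0$ and $\Re\rho(y+w)<\rho(A+B)$. If the contour $\Gamma$ has $\Lambda^+$ on its right and $-y-\Lambda^+$ on its left, then
$$
\int_\Gamma f_{y,w}\,d\rho=r_{1,\beta}\,\frac{\Phi(y+w)}{\Phi(y)\Phi(w)}\,.
$$
\end{lemma}

\begin{proof}
The integrand decays exponentially in vertical strips, and the integral $I(y,w)$ is holomorphic in the stated domain. Let $a=\ee(y_1)$ and $b=\ee(w_1)$. By \eqref{eq:Phi},
$$
f_{y+A,w}=f_{y,w}-a\,f_{y,w+A},\qquad b\,f_{y+A,w}(z-A)=f_{y,w}(z)-f_{y,w+A}(z).
$$
When the three pairs of parameters lie in the domain, we integrate and obtain
$$
I(y+A,w)=\frac{1-a}{1-ab}\,I(y,w),\qquad I(y,w+A)=\frac{1-b}{1-ab}\,I(y,w).
$$
The same holds for $B$, with $a=\ee(y_2/\beta)$ and $b=\ee(w_2/\beta)$. So $C(y,w)=I(y,w)\Phi(y)\Phi(w)/\Phi(y+w)$ is invariant under these four shifts.

For fixed $w$, the variable $y$ ranges over left half-planes with a discrete set removed. Two generic points congruent modulo $\Lambda$ have a common translate by $-\Lambda^+$, so $C$ takes the same value at both. Thus $C$ is independent of $y$. The same argument in the right half-planes shows that it is independent of $w$.

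Finally, take $0<\rho(y)<\rho(A+B)$ and $w=t\to0^+$. The lower halves of the $c$ paths give a bounded contribution, and each upper half gives $(1+o(1))\,i\beta/(2\pi ct)$. Since $\Phi(t)\sim-2\pi it\,r_{1,\beta}/\beta$, we get $C=r_{1,\beta}$.
\end{proof}

\subsection{From the integral to a finite sum}

For $x\in K$ with $(s\beta-1)x\in L$, put $\tilde x=(x,s\beta x)\in M$. These points form the subgroup $\Sigma$ defined by $U=V^s$. Let $\delta=\tilde\tau=A-B$. Then
$$
\rho(\delta)>0,\qquad\Sigma\cap\Lambda=\ZZ\delta,\qquad\Sigma/\ZZ\delta=T[s\beta-1].
$$

\begin{lemma}\label{lem:sum}
Let $y\in\Sigma\setminus\ZZ\delta$ and $a=\ee(y_1)$. Let $w\in M$ satisfy
$$
\chi(\delta,w)=a^{(s-1)/2},\qquad\Re\rho(w)>0,\qquad\Re\rho(y+w)<0 .
$$
Put $w^+=w+B$ if $s=1$ and $w^+=w$ if $s=-1$. If $\mathcal R$ is a system of representatives of $\Sigma/\ZZ\delta$ containing $0$ and $\delta-y$, then
$$
\sum_{z\in\mathcal R}\frac{\Phi(z+B)}{\Phi(z+y+B)}\,\chi(z,w)=\frac{\beta-s}\beta\,r_{1,\beta}\,\frac{\Phi(y+w^+)}{\Phi(y+B)\,\Phi(w^+)}\,.
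$$
\end{lemma}

\begin{proof}
Let $h(z)$ be the summand. By \eqref{eq:Phi},
\begin{align*}
h(z)&=(1-U)(1-a^sV)\,f_{y,w}(z),\\
h(z+\delta)&=a^{(s-1)/2}(1-V)(1-aU)\,f_{y,w}(z).
\end{align*}
For both values of $s$, the difference is $(1-a^s)(1-UV^{-s})f_{y,w^+}(z)$. The function $UV^{-s}=\chi(A-sB,z)$ is $\delta$-periodic. So $G=h/(1-UV^{-s})$ satisfies
\begin{equation}\label{eq:telescope}
G(z)-G(z+\delta)=(1-a^s)\,f_{y,w^+}(z).
\end{equation}
Since $\rho(A-sB)>0$, the hypotheses imply that $G$ decays exponentially in vertical strips.

The poles of $h$ lie in $A+\Lambda^+$ and in $-y-B-\Lambda^+$, and none of them is in $\Sigma$. The other poles of $G$ are the points $z\in\Sigma$, with residues $-\beta h(z)/\bigl(2\pi i(\beta-s)\bigr)$.

Choose $\Gamma$ as in Lemma \ref{lem:int}, in such a way that the points of $\Sigma$ on its right are exactly those of $\mathcal R+\NN\delta$. This is possible because $\Sigma\cap\Lambda^+=\{0\}$ and $\Sigma\cap(-y-\Lambda^+)=\{-y\}$, while $0$ and $\delta-y$ belong to $\mathcal R$. Each pole of $h$ lies on the same side of $\Gamma$ and of $\Gamma+\delta$. The only poles of $G$ that change sides are thus the points of $\mathcal R$, and
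$$
\int_\Gamma G\,d\rho-\int_{\Gamma+\delta}G\,d\rho=\frac\beta{\beta-s}\sum_{z\in\mathcal R}h(z).
$$
We conclude by \eqref{eq:telescope}, Lemma \ref{lem:int} and the relation $\Phi(y)=(1-a^s)\Phi(y+B)$.
\end{proof}

\subsection{The unit of norm $1$ and the projector}

Take $\beta=u^2$, so that $\Sigma/\ZZ\delta=T[nd]$. From now on $x,y,w$ denote elements of $K$ or of $K/L$. For $x\notin L$ we have $\Phi(\tilde x+B)=F(x)$. By \eqref{eq:PhiAB} and Proposition \ref{prop:FPsi}(ii), $\Phi(B)=u$ and $\Phi(A)=1/u$. Accordingly, extend $F$ in two ways by $F^\pm(0)=u^{\pm1}$. By \eqref{eq:chi},
$$
[x,w]:=\chi(\tilde w,\tilde x)=\ee\bigl(\omega((u^2-1)w,x)\bigr).
$$
Let $y$, $w$ and $y+w$ be non-zero in $T[nd]$. Changing the lifts by multiples of $\tau$, we can meet the inequalities of Lemma \ref{lem:sum}. We obtain the relation of \cite[Theorem 2]{RW}:
\begin{equation}\label{eq:plus}
\sum_{x\in T[nd]}\frac{F^+(x)}{F^-(x+y)}\,[x,w]=nd\,\frac{F(y+w)}{F(y)F(w)}\,.
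\end{equation}

\begin{lemma}\label{lem:proj}
The matrix $\Xi=\sum_{x\in H}F^+(x)D_x$ satisfies
\begin{equation}\label{eq:Xi}
\Xi=\sum_{x\in H}F^-(x)^{-1}D_x^{-1},\qquad\Xi^2=nd\,\Xi+d^2I .
\end{equation}
\end{lemma}

\begin{proof}
Let $y\in H\setminus\{0\}$. The solutions $w\in T[nd]$ of $(\eta-1)w=y$ form a coset of $T[n]$. Each of them is non-zero and satisfies $y+w=\eta w$. By \eqref{eq:units}, $[x,w]=\kappa(y,x)$ for $x\in H$.

For $x\notin L$ we have $\Theta(\tilde x+B)=F(x)F(\tau-x)=F(x)F(-x)$, and $\Theta(B)=1$. Compare the values of \eqref{eq:Theta} at $z=\tilde w+B$ and at $z=B$. Since $F$ is $\eta$-invariant, this gives $F(y)F(-y)=\kappa(y,y)$. As $D_y^{-1}=\kappa(y,y)D_{-y}$, the first formula follows.

Multiplying the two expressions of $\Xi$, we get
$$
\Xi^2=\sum_{y\in H}D_y^{-1}\sum_{x\in H}\frac{F^+(x)}{F^-(x+y)}\,\kappa(y,x).
$$
For $y\ne0$, average \e{eq:plus} over the coset of solutions $w$. The orthogonal of $T[n]$ for $[\,\cdot\,,\cdot\,]$ is $H$, so the left side becomes the inner sum. The right side is $nd/F(y)$, because $F(\eta w)=F(w)$. For $y=0$ the inner sum is $d^2-1+u^2=d^2+nd/F^-(0)$.
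\end{proof}

\subsection{The unit of norm $-1$}

Take now $\beta=u$. Extend $\Psi$ in two ways by
$$
\Psi^\pm(\lambda)=\pm u^{\pm1/2}\sg(\lambda)\qquad(\lambda\in L).
$$
Both extensions still transform under $L$ by the factor $J$.

\begin{proposition}\label{prop:minus}
Let $(u^2-1)w\in L$ and $y\equiv(u-1)w\not\equiv0$. Then
\begin{equation}\label{eq:minus}
\sum_{x\in T[u+1]}\frac{\Psi^+(x)\,\Psi(y)}{\Psi^-(x+y)}\,\ee\Bigl(\tfrac12\omega(y,x)+\omega\bigl(w,(u+1)x\bigr)\Bigr)=\frac{u+1}{\sqrt u}\cdot\frac1{F(w)}\,,
\end{equation}
and each term depends only on the classes of $x$, $y$, $w$ modulo $L$.
\end{proposition}

\begin{proof}
A term is clearly unchanged when $\lambda\in L$ is added to $w$. The same holds for $y$, by the transformation law of $\Psi$. Adding $\lambda$ to $x$ multiplies it by $\ee\bigl(\omega(y+(1-u^{-1})w,\lambda)\bigr)$, which is $1$ because $u^{-1}w\equiv uw$.

We apply Lemma \ref{lem:sum} to the points $\tilde y=(y,-uy)$ and $\hat w=\bigl(w,u(w+y)\bigr)$ of $M$. They satisfy $\chi(\delta,\hat w)=\ee(-y)$. Replacing $(w,y)$ by $(w+k\tau,y-l\tau)$ adds $k(u+1)-l$ to $c\rho(\hat w)$ and $k(u+1)-lu$ to $c\rho(\hat w+\tilde y)$. As $u>1$, the inequalities of the lemma can be met. Now \eqref{eq:swap} says that
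$$
\Phi(\hat w+\tilde y)=\Phi(\hat w)/F(w),
$$
and \eqref{eq:chi} gives
$$
\chi(\tilde x,\hat w)=\ee\bigl(-x\,\omega(1,y)+\omega(w,(u+1)x)\bigr).
$$

For $x\notin L$, the definition \eqref{eq:Psi} reads $\Phi(\tilde x+B)=r_{1,u}\Psi(x)/\bigl(\sqrt u\,\theta_1(x)\bigr)$. By \eqref{eq:PhiAB}, this also holds at $x=0$ with $\Psi^+$ and at $x=\tau$ with $\Psi^-$. These are the two exceptional values that occur in the sum over $\mathcal R$. Finally, by \eqref{eq:omega},
$$
\frac{\theta_1(x+y)}{\theta_1(x)\theta_1(y)}\,\ee\bigl(-x\,\omega(1,y)\bigr)=\ee\Bigl(\frac{y\,\omega(1,x)-x\,\omega(1,y)}2\Bigr)=\ee\bigl(\tfrac12\omega(y,x)\bigr).
$$
Substituting these expressions in Lemma \ref{lem:sum} gives \eqref{eq:minus}.
\end{proof}

\begin{lemma}\label{lem:column}
For $w\in H\setminus P$, with any lift in \eqref{eq:v},
\begin{equation}\label{eq:column}
\sum_{a\in P}\frac{\kappa(a,w)}{F(w+a)}=\frac{u-1}{\sqrt u}\cdot\frac{v(-w)}{\kappa(w,w)}\,.
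\end{equation}
\end{lemma}

\begin{proof}
Since $u-1$ kills $P$, we may expand all the numbers $1/F(w+a)$ by \eqref{eq:minus} with the same $y$. Write $x=\eta p$. The term of index $x$ is then multiplied by
$$
\sum_{a\in P}\ee\bigl(\omega(a,\mu)\bigr),\qquad\mu=(u+1)\eta p+d\eta^{-1}w\in L .
$$
This sum is $d$ if $\mu/(\xi-1)\in L$, and $0$ otherwise. Put
$$
p_0=-\frac{\varepsilon(\xi+1)}{\varepsilon+1}\,w,\quad\text{so that}\quad(u+1)p_0=-d\eta w,\quad(1-\eta)p_0=(u-1)w .
$$
From \eqref{eq:units} and $\eta^{-1}w\equiv u\varepsilon w$ we get $\mu/(\xi-1)\equiv u(\varepsilon+1)(p-p_0)$. So the surviving indices are $p=p_0+t$ with $t\in T[\varepsilon+1]$, and there are $n$ of them.

For such a $p$ we may use the lift $y=(1-\eta)p$. Then $p\notin L$, $x+y=p$ and $\Psi(x)=\Psi(x+y)$. The corresponding term of \eqref{eq:minus} is thus
$$
\mathcal T(p)=\Psi\bigl((1-\eta)p\bigr)\,\ee\Bigl(\tfrac12\omega(p,\eta p)+\omega\bigl(w,(u+1)\eta p\bigr)\Bigr).
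$$
We claim that these $n$ terms are equal. Put $\nu=(\varepsilon+1)t\in L$ and $\lambda=(1-\eta)t=\nu-\varepsilon\nu$. Proposition \ref{prop:FPsi}(i) gives
$$
\frac{\mathcal T(p_0+t)}{\mathcal T(p_0)}=\sg(\lambda)\,\ee\bigl(\tfrac12\omega(t,\eta t)\bigr)\,\ee\Bigl(\omega(\lambda,p_0)+\omega\bigl(w,(u+1)\eta t\bigr)\Bigr).
$$
Since $\varepsilon+1$ has norm $n$, we have $\omega(t,\eta t)=n\,\omega(t,\varepsilon t)=\omega(\nu,\varepsilon\nu)$. Also $\sg(\lambda)=(-1)^{\omega(\nu,\varepsilon\nu)}$, so the first two factors cancel. By \eqref{eq:omega}, the remaining exponent is
$$
-\omega\bigl(\nu,(\xi+1)w\bigr)-\omega\bigl(\nu,u^{-1}(\xi+1)w\bigr).
$$
It is an integer, because $(\xi+1)w\in Q$ and $u$ acts on $Q$ as $-1$. This proves the claim.

It remains to compute $\mathcal T(p_0)$. The number $p_0/w$ has norm $d/n$, so $\omega(p_0,\eta p_0)=d\,\omega(w,\varepsilon w)$. Since $\eta^3$ acts trivially on $H$,
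$$
\ee\bigl(\omega(w,(u+1)\eta p_0)\bigr)=\ee\bigl(-d\,\omega(w,\eta^2w)\bigr)=\kappa(w,w)^{-1}.
$$
Hence $\mathcal T(p_0)=v(-w)/\kappa(w,w)$. The total coefficient is $nd\sqrt u/(u+1)=(u-1)/\sqrt u$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $d\varepsilon-u=\xi$, we have $\Pi=(d\varepsilon I-\Xi)/(d\xi)$. By Lemma \ref{lem:proj}, $(\Xi-d\varepsilon I)(\Xi+d\varepsilon^{-1}I)=0$, which means that $\Pi^2=\Pi$. As $\tr\Pi=1$, the rank is one. The two expressions of $\Xi$ give the values of $\tr(\Pi D_x^{\mp1})$.

Only the $D_a$ with $a\in P$ contribute to the diagonal of $\Pi$. They act by $D_ab_w=\ee(-d\,\omega(a,w))\,b_w$, and $F(a)=1$ for $a\ne0$ by Proposition \ref{prop:FPsi}(ii). Therefore, for $w\ne0$,
$$
\Pi_{0,0}=\frac1d\Bigl(1-\frac{d-1}\xi\Bigr)=-\frac{\xi-2}{\xi(\xi-1)}\,,\qquad
\Pi_{w,w}=\frac1d\Bigl(1+\frac1\xi\Bigr)=\frac1{\xi(\xi-1)}\,.
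$$
This is \eqref{eq:main} on the diagonal.

Next let $w\in W\setminus\{0\}$. In the first formula \eqref{eq:Xi}, the terms that send $b_0$ into $\CC b_w$ are those with $x=-w+a$, $a\in P$. For them,
$$
D_{-w+a}^{-1}\,b_0=\kappa(a,-w)\,D_{-w}^{-1}\,b_0=\kappa(a,-w)\,\kappa(w,w)\,b_w .
$$
Lemma \ref{lem:column}, applied to $-w$, gives $\Xi_{w,0}=(u-1)\,v(w)/\sqrt u$. By \eqref{eq:units},
$$
\frac{u-1}{\sqrt u}=(\xi+1)\,\frac{\varepsilon-1}{\sqrt\varepsilon}=(\xi+1)\,v(0).
$$
Hence $\Pi_{w,0}=-v(0)v(w)/\bigl(\xi(\xi-1)\bigr)$, and this holds for $w=0$ as well. So the image of $\Pi$ is spanned by $\sum_wv(w)b_w$. No coordinate of this vector vanishes, so each column of $\Pi$ is determined by its diagonal entry. This proves \eqref{eq:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} J. E. Andersen and R. Kashaev, \emph{A TQFT from quantum Teichm\"uller theory}, Comm. Math. Phys. 330 (2014), 887--934.

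\bibitem{Ap} D. M. Appleby, \emph{Symmetric informationally complete-positive operator valued measures and the extended Clifford group}, J. Math. Phys. 46 (2005), 052107.

\bibitem{ABGHM} M. Appleby, I. Bengtsson, M. Grassl, M. Harrison and G. McConnell, \emph{SIC-POVMs from Stark units: prime dimensions $n^2+3$}, J. Math. Phys. 63 (2022), 112205.

\bibitem{AFK} M. Appleby, S. Flammia and G. Kopp, \emph{A constructive approach to Zauner's conjecture via the Stark conjectures}, arXiv:2501.03970.

\bibitem{AFK2} M. Appleby, S. Flammia and G. Kopp, \emph{The twisted convolution identity and ghost $r$-SICs from finite quantum dilogarithms}, preprint, 2026.

\bibitem{BGM} I. Bengtsson, M. Grassl and G. McConnell, \emph{SIC-POVMs from Stark units: dimensions $n^2+3=4p$, $p$ prime}, arXiv:2403.02872.

\bibitem{Di} T. Dimofte, \emph{Complex Chern--Simons theory at level $k$ via the 3d--3d correspondence}, Comm. Math. Phys. 339 (2015), 619--662.

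\bibitem{Fa} L. D. Faddeev, \emph{Discrete Heisenberg--Weyl group and modular group}, Lett. Math. Phys. 34 (1995), 249--254.

\bibitem{FKV} L. D. Faddeev, R. M. Kashaev and A. Yu. Volkov, \emph{Strongly coupled quantum discrete Liouville theory I: algebraic approach and duality}, Comm. Math. Phys. 219 (2001), 199--219.

\bibitem{GK} S. Garoufalidis and R. Kashaev, \emph{Evaluation of state integrals at rational points}, Commun. Number Theory Phys. 9 (2015), 549--582.

\bibitem{GRW} S. Garoufalidis, D. Radchenko and C. Wheeler, \emph{Real quadratic fields and finite quantum dilogarithms II: traces of quantum modular cocycles}, arXiv:2611.12257.

\bibitem{Ko} G. S. Kopp, \emph{The Shintani--Faddeev modular cocycle: Stark units from $q$-Pochhammer ratios}, arXiv:2411.06763.

\bibitem{RW} D. Radchenko and C. Wheeler, \emph{Real quadratic fields and finite quantum dilogarithms I}, arXiv:2609.21892.

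\bibitem{RW2} D. Radchenko and C. Wheeler, manuscript on the rank one abelian Stark conjecture for real quadratic fields, 2026; quoted here from \cite[\S1.2]{GRW}.

\bibitem{Sc} A. J. Scott, \emph{SICs: extending the list of solutions}, arXiv:1703.03993.

\bibitem{Sh} T. Shintani, \emph{On a Kronecker limit formula for real quadratic fields}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 24 (1977), 167--199.

\bibitem{St} H. M. Stark, \emph{$L$-functions at $s=1$. III. Totally real fields and Hilbert's twelfth problem}, Adv. Math. 22 (1976), 64--84.

\bibitem{Ta} T. Tao, \emph{An uncertainty principle for cyclic groups of prime order}, Math. Res. Lett. 12 (2005), 121--127.

\bibitem{VO} I. Van Loo and F. Oggier, \emph{Real fiducial vectors only exist in dimensions $d\equiv3\pmod4$}, arXiv:2610.13168.

\bibitem{Za} G. Zauner, \emph{Quantendesigns: Grundz\"uge einer nichtkommutativen Designtheorie}, thesis, Universit\"at Wien, 1999.

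\bibitem{Zh} C. Zhang, \emph{A modular-type formula for the infinite product $(1-x)(1-xq)(1-xq^2)(1-xq^3)\cdots$}, arXiv preprint, 2009, revised 2011.

\end{thebibliography}

\end{document}
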